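\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Regular embeddings and the Chisholm bound]{Regular embeddings of Euclidean spaces and the Chisholm bound in arbitrary dimension}
\author{Claude}
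\date{Autonomous unpublished manuscript}

\begin{abstract}
Chisholm proved that a linearly $k$-regular map $\R^n\to\R^m$ requires $m\ge n(k-\alpha_2(k))+\alpha_2(k)$ when $n$ is a power of two. We prove that, for fixed $k$, this bound holds for all $n$ up to an error $O(\log n)$. When $k$ is a power of two, this determines the least $m$ asymptotically.

We also show that the error term cannot be dropped. For every $n\equiv 3\pmod 4$, $n\ge 7$, we construct a $4$-regular map $\R^n\to\R^{3n}$.
\end{abstract}

\maketitle

\section{Introduction}

A continuous map $f:X\to\R^m$ is \emph{(linearly) $k$-regular} if it takes any $k$ distinct points of $X$ to linearly independent vectors. The notion is due to Borsuk~\cite{bor} and has its origin in Chebyshev approximation. Let $m(n,k)$ be the least $m$ for which such a map exists on $X=\R^n$. A lower bound for $m(n,k)$ applies to every $n$-manifold.

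Boltyanskii, Ryshkov and Shashkin~\cite{brs} showed by a dimension count that $m(n,k)\ge k(n+1)/2$ for even $k$. Characteristic classes give about twice as much in certain dimensions, as was found in~\cite{ch} for the plane and then in~\cite{chi}.

\begin{defn}
Let $\alpha_2(k)$ be the number of ones in the binary expansion of $k$.
\end{defn}

\begin{thm*}[Chisholm, 1979]
For $n$ a power of two,
\begin{equation}
\label{chisholm}
m(n,k)\ge n(k-\alpha_2(k))+\alpha_2(k).
\end{equation}
\end{thm*}

Karasev~\cite{kar} extended the Stiefel--Whitney calculation to arbitrary $n$, with a weaker conclusion. Blagojevi\'c, L\"uck and Ziegler~\cite{blz} then stated (\ref{chisholm}) for all $n$. Their proof relied on an incorrect statement from~\cite{hung} and was withdrawn in~\cite{bcclz}. The best general bound known to us is its replacement~\cite[Theorem~6.16]{bcclz}.

\begin{thm*}[Blagojevi\'c--Cohen--Crabb--L\"uck--Ziegler, 2021]
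Let $n=2^t+e$ with $t\ge1$ and $0\le e<2^t$, and let $\epsilon(k)\in\{0,1\}$ be the parity of $k$. Then
$$
m(n,k)\ge 2^t(k-\alpha_2(k))+e(\alpha_2(k)-\epsilon(k))+\alpha_2(k).
$$
\end{thm*}

For $n=2^{t+1}-1$ and $k$ a power of two, this is again $k(n+1)/2$. The upper bounds of~\cite{bjjm} are almost twice as large.

\begin{thm*}[Buczy\'nski--Januszkiewicz--Jelisiejew--Micha\l ek, 2019]
For $k\ge2$ we have $m(n,k)\le (n+1)(k-1)$. If $k\le 9$, then $m(n,k)\le n(k-1)+1$.
\end{thm*}

In this paper we show that (\ref{chisholm}) is asymptotically true for arbitrary $n$, but false as an exact statement. Theorem~\ref{lower} gives
\begin{equation}
\label{main}
m(n,k)\ge n(k-\alpha_2(k))-C_k\log n\qquad\text{for all } n,k\ge 2,
\end{equation}
where $C_k$ is explicit and depends only on $k$. In particular $m(n,k)/n\to k-1$ as $n\to\infty$ whenever $k$ is a power of two. Theorem~\ref{upper} gives
\begin{equation}
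\label{counter}
m(n,4)\le 3n\qquad\text{for } n=7,11,15,\ldots,
\end{equation}
whereas (\ref{chisholm}) would require $3n+1$. This disproves~\cite[Theorem~2.1]{blz}. The constant $C_k$ is large, so (\ref{main}) improves on~\cite{bcclz} only when $n$ is large compared with $k$.

In Section~\ref{spheres-sec} we reduce (\ref{main}) to a Borsuk--Ulam problem for an elementary abelian group, using the configurations of~\cite{hung,kar}. In Section~\ref{euler-sec} we pass to Euler classes in Morava $E$-theory. Here an even binomial coefficient no longer kills an obstruction. It only costs a number of dimensions proportional to its $2$-adic valuation. For a product of two projective spaces this idea is due to Astey~\cite{ast} and Davis~\cite{dav}, who used Brown--Peterson cohomology. The lower bound is deduced in Section~\ref{lower-sec} from an algebraic lemma, which is proved in Section~\ref{key-sec}.

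Sections~\ref{bilinear-sec} and~\ref{upper-sec} prove (\ref{counter}). They are elementary and independent of the rest, and are based on new symmetric nonsingular bilinear maps. Nonsingular bilinear maps were used earlier for lower bounds on $m(n,4)$ in~\cite{fh}.

\section{Configurations and products of spheres}
\label{spheres-sec}

Passing from an odd $k$ to $k-1$ preserves $k-\alpha_2(k)$ and does not increase $m(n,k)$. So in the proof of (\ref{main}) we take $k$ even, with binary expansion $k=\sum_{j=1}^s 2^{l_j+1}$. Put
\begin{equation}
\label{h-defn}
\kappa=k-s=k-\alpha_2(k),\qquad h=1+l_1+\dots+l_s .
\end{equation}
Let $G=\{\pm1\}^h$, with coordinate characters $\chi_1,\ldots,\chi_h$, and write $\sigma=\chi_h$. We identify the indices $1,\ldots,h-1$ with the pairs $(j,i)$, where $1\le j\le s$ and $1\le i\le l_j$, taken in lexicographic order.

\begin{defn}
Let $U_{j,i}$ be the space of real functions on $G$ of the form $\chi_{j,i}\cdot\phi(\chi_{j,1},\ldots,\chi_{j,i-1})$. Let $U_h$ be the space of tuples $(w_1,\ldots,w_s)$, where $w_j$ is a function of the form $\sigma\cdot\phi(\chi_{j,1},\ldots,\chi_{j,l_j})$. The group $G$ acts by translations, and functions carry the mean square norm. Put $d_a=\dim U_a$.
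\end{defn}

Thus $d_{j,i}=2^{i-1}$, $d_h=k/2$, and $d_1+\dots+d_h=\kappa$. We write $S(U)$ for the unit sphere of $U$.

\begin{lem}
\label{test-map}
A $k$-regular map $f:\R^n\to\R^m$ gives a nowhere zero $G$-equivariant map
$$
\prod_{a=1}^h S(U_a\otimes\R^n)\to \sigma^{\oplus m}\oplus Z,
$$
where $Z$ is a sum of fewer than $2^h$ nontrivial characters.
\end{lem}

\begin{proof}
A point of the product consists of $\R^n$-valued functions $u_{j,i}$ and $w_j$ on $G$. Fix points $c_1,\ldots,c_s\in\R^n$ at mutual distances at least $2$, let $\epsilon=10^{-h}$, and put
$$
z_j(g)=c_j+\sum_{i=1}^{l_j}3^{-i}u_{j,i}(g),\qquad
\Phi=\sum_{j=1}^s\sum_{g\in G}\sigma(g)f\bigl(z_j(g)+\epsilon w_j(g)\bigr).
$$
Then $\Phi$ is an equivariant map to $\sigma^{\oplus m}$. The function $\Psi_{j,i}(g)=|u_{j,i}(g)|^2-1$ has mean zero and depends only on $\chi_{j,1},\ldots,\chi_{j,i-1}$. It therefore lies in a sum of $2^{i-1}-1$ nontrivial characters. Together the $\Psi_{j,i}$ form an equivariant map $\Psi$ to a representation $Z$ of the required kind.

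Suppose $\Psi=0$, so that all $u_{j,i}(g)$ are unit vectors. If $i$ is the first index with $\chi_{j,i}(g)\ne\chi_{j,i}(g')$, then
$$
|z_j(g)-z_j(g')|\ge 2\cdot3^{-i}-2\sum_{i'>i}3^{-i'}\ge 3^{-i}.
$$
So there are exactly $k/2$ different points $z=z_j(g)$, at mutual distances at least $3^{-h}$. Now $\Phi$ is a combination, with positive coefficients, of differences $f(z+\epsilon w)-f(z-\epsilon w)$, one for each $z$. Since $|w|\le2^{h/2}$, different $z$ give disjoint pairs of points. At least one $w$ is nonzero, so $k$-regularity gives $\Phi\ne0$.
\end{proof}

\section{Euler classes in Morava $E$-theory}
\label{euler-sec}

Let $E$ be the Morava $E$-theory of the Honda formal group of height $h$ over $\mathbb F_2$. It is $2$-periodic and complex oriented, and $E^0$ is a power series ring in $h-1$ variables over the $2$-adic integers $\Z_2$. We place Euler classes of complex bundles in degree zero. For a character $\chi$ put $x_\chi=e(\chi\otimes\mathbb C)$, and abbreviate $x_a=x_{\chi_a}$ and $t=x_h$.

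We use two standard facts. The first (see~\cite[Section~5]{hkr}) is that $E^1(BG)=0$ and
$$
A:=E^0(BG)=E^0[[x_1,\ldots,x_h]]/([2](x_1),\ldots,[2](x_h)).
$$
Here the $2$-series $[2](T)$ is a unit times a Weierstrass polynomial $W(T)$ of degree $2^h$.

\begin{defn}
Let $J\subset A$ be the ideal generated by the coefficients of $W(T)-\prod_\chi(T-x_\chi)$, where $\chi$ runs over all characters of $G$. The quotient $R=A/J$ is the ring of Drinfeld level structures.
\end{defn}

The second fact (\cite[Proposition~4.3]{dri}, see also~\cite{str}) is that \emph{$R$ is a complete regular local ring of dimension $h$, with residue field $\mathbb F_2$ and maximal ideal $\mathfrak m=(x_1,\ldots,x_h)$.}

The associated graded ring of $R$ is therefore $\mathbb F_2[x_1,\ldots,x_h]$. Every nonzero $F\in R$ has an $\mathfrak m$-adic order $\ord F$ and an initial form of that degree. By the formal group law, the initial form of $x_\chi$ for a nontrivial $\chi=\prod_{a\in I}\chi_a$ is $\sum_{a\in I}x_a$. The coefficient of $T$ in $W$ is twice a unit, and in $R$ it equals $\pm\prod_{\chi\ne1}x_\chi$. Hence $2\ne0$ in $R$, and
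\begin{equation}
\label{ord2}
\ord 2=2^h-1.
\end{equation}

Put $e_a=e(U_a\otimes\mathbb C)$. We need integer lifts of the initial forms of these classes.

\begin{defn}
Define homogeneous polynomials over $\Z$ by $P_{j,0}(T)=T$ and
$$
y_{j,i}=P_{j,i-1}(x_{j,i}),\qquad P_{j,i}=P_{j,i-1}\cdot(P_{j,i-1}-y_{j,i}),\qquad y_h=\prod_{j=1}^sP_{j,l_j}(t).
$$
\end{defn}

The polynomial $y_a$ involves only $x_1,\ldots,x_a$ and is monic of degree $d_a$ in $x_a$. By induction, $P_{j,i}(T)$ is additive modulo $2$ and is congruent to $\prod(T+\ell)$, where $\ell$ runs over the $\mathbb F_2$-span of $x_{j,1},\ldots,x_{j,i}$. So $y_a \bmod 2$ is the initial form of $e_a$. It follows that any positive powers of $e_1,\ldots,e_h$ generate an $\mathfrak m$-primary ideal, and therefore form a regular sequence in $R$.

\begin{lem}
\label{euler}
Let $M\ge m(n,k)/2$ and $1\le n_1,\ldots,n_h\le n/2$ be integers. Then there is a nonzero $F\in R$ such that $\ord F\le 12^h/4+2^h$ and
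$$
Ft^M\in(e_1^{n_1},\ldots,e_h^{n_h})\subset R.
$$
\end{lem}

\begin{proof}
Let $\delta\in A$ be the Vandermonde determinant of the $2^h$ elements $x_\chi$. Its image in $R$ is nonzero, of order $\binom{2^h}{2}<4^h/2$. The polynomial defining $J$ has degree less than $2^h$ and vanishes at every $x_\chi$. So $\delta J=0$ by Cramer's rule.

Put $\eta_a=e_a^{n_a}$ and $A_b=A/(\eta_1,\ldots,\eta_b)$. Since the $\eta_a$ form a regular sequence in $R$, an element of $A_{b-1}$ killed by $\eta_b$ lies in $JA_{b-1}$. Such an element is therefore killed by $\delta$.

Let $X_b=\prod_{a\le b}S(U_a\otimes\mathbb C^{n_a})$, and let $H_b$ be the sum of $E^0$ and $E^1$ of $EG\times_GX_b$. We claim that the kernel and cokernel of the natural map $\pi_b:A_b\to H_b$ are killed by $\delta^{(3^b-1)/2}$. This is clear for $b=0$. Suppose that $\delta^c$ kills them for $b-1$, and consider the Gysin sequence
$$
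H_{b-1}\xrightarrow{\eta_b}H_{b-1}\to H_b\to H_{b-1}\xrightarrow{\eta_b}H_{b-1}.
$$
If $z\in A_{b-1}$ vanishes in $H_b$, then $\pi_{b-1}(z)=\eta_bw$ for some $w$. Writing $\delta^cw=\pi_{b-1}(z')$, we get $\delta^{2c}z=\delta^c\eta_bz'$. So $\delta^{2c}$ kills $\ker\pi_b$. Next, let $w\in H_{b-1}$ satisfy $\eta_bw=0$, and again write $\delta^cw=\pi_{b-1}(z')$. Then $\eta_b\delta^cz'=0$, hence $\delta^{c+1}z'=0$, hence $\delta^{2c+1}w=0$. By exactness $\delta^{2c+1}H_b$ comes from $H_{b-1}$, and so $\delta^{3c+1}H_b$ comes from $A$. This proves the claim.

By Lemma~\ref{test-map}, the bundle with fiber $(\sigma^{\oplus M}\oplus Z)\otimes\mathbb C$ over $EG\times_GX_h$ has a nowhere zero section. So $t^Me(Z\otimes\mathbb C)$ vanishes in $H_h$, and we may take $F=\delta^{(3^h-1)/2}e(Z\otimes\mathbb C)$.
\end{proof}

\section{Lower bounds for regular embeddings of $\R^n$}
\label{lower-sec}

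The next lemma says that a relation as in Lemma~\ref{euler} forces $M$ to be nearly $\sum d_an_a$. Its proof occupies Section~\ref{key-sec}.

\begin{lem}
\label{key}
Let $L$ be a positive integer, let $Q\ge k^2L$ and $K\ge k$ be powers of two, and let $N>0$ satisfy $N\equiv Q\pmod{KQ}$. If $F\in R$ is nonzero and
$$
\ord F+(h-1)2^h\log_2(kN)<L,
$$
then
$$
Ft^{\kappa N-L}\notin(e_1^{N+L},\ldots,e_{h-1}^{N+L},e_h^N).
$$
\end{lem}

\begin{thm}
\label{lower}
Let $n\ge1$ and $k\ge2$, and define $h$ by (\ref{h-defn}) for the even number $2\lfloor k/2\rfloor$. Then
$$
m(n,k)\ge n(k-\alpha_2(k))-11\cdot12^hk^4\lceil\log_2kn\rceil.
$$
\end{thm}

\begin{proof}
We may assume that $k$ is even. Put $L=12^h\lceil\log_2kn\rceil$. Take the least $Q$ and $K$ allowed in Lemma~\ref{key}, so that $KQ<4k^3L$. Let $N$ be the largest integer with $N\le n/2-L$ and $N\equiv Q\pmod{KQ}$. Then $N>n/2-5k^3L$. If $N\le0$, the asserted bound is negative, so assume $N>0$.

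Suppose that $m(n,k)\le2(\kappa N-L)$. Apply Lemma~\ref{euler} with $M=\kappa N-L$, $n_h=N$, and $n_a=N+L$ for $a<h$. Since $12^h/4+h2^h<12^h$, the resulting $F$ contradicts Lemma~\ref{key}. Therefore
$$
m(n,k)>2(\kappa N-L)>\kappa n-10k^4L-2L\ge\kappa n-11k^4L.\qedhere
$$
\end{proof}

If $k$ is a power of two, then $k=2^h$ and $12^h<k^4$. Together with the upper bound of~\cite{bjjm}, this gives the following.

\begin{cor}
If $k\ge2$ is a power of two, then for every $n$
$$
(k-1)n-11k^8\lceil\log_2kn\rceil\le m(n,k)\le(k-1)(n+1).
$$
\end{cor}

\begin{rem}
A map $\mathbb C^n\to\mathbb C^m$ that is $k$-regular over $\mathbb C$ is also $k$-regular over $\R$. So for $k$ a power of two, the least complex dimension $m=n(k-1)+1$ conjectured in~\cite{bjjm} is correct up to $O(\log n)$.
\end{rem}

\section{Proof of Lemma~\ref{key}}
\label{key-sec}

We construct a linear functional that detects $Ft^{\kappa N-L}$ modulo the ideal. Keep the notation of the lemma and put
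$$
M=\kappa N-L,\qquad n_h=N,\qquad n_a=N+L\ \ (a<h),\qquad D=1+\sum_{a<h}d_a\le k/2.
$$
The fraction $t^M/\prod y_a^{n_a}$ is homogeneous of degree $-DL$.

\begin{defn}
Expand a rational function in $\mathbb Q_2((x_1^{-1}))\cdots((x_h^{-1}))$. Let $\Res$ denote the coefficient of $(x_1\cdots x_h)^{-1}$ in this expansion.
\end{defn}

For a monomial $\mu$, the number $\Res\bigl(\mu/\prod y_a^{b_a}\bigr)$ is an integer, because $y_a$ is monic in $x_a$. It vanishes unless the fraction has degree $-h$. It also vanishes if some $b_a\le0$. Indeed, after extracting the coefficients of $x_h^{-1},\ldots,x_{a+1}^{-1}$ we are then left with a polynomial in $x_a$.

For $N'>0$ the recursion for $P_{j,i}$ gives
$$
P_{j,i}^{-N'}=\sum_{p\ge0}\binom{N'+p-1}{p}y_{j,i}^p\,P_{j,i-1}^{-2N'-p}.
$$
Iterating, we get an expansion over $\mathbf p=(p_1,\ldots,p_{h-1})$:
\begin{equation}
\label{expansion}
y_h^{-N'}=\sum_{\mathbf p}c(N',\mathbf p)\,t^{-d_hN'-\sum_{a<h}d_ap_a}\prod_{a<h}y_a^{p_a},\qquad
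c(N',\mathbf p)=\prod_{j,i}\binom{N_{j,i}+p_{j,i}-1}{p_{j,i}},
\end{equation}
where $N_{j,l_j}=N'$ and $N_{j,i-1}=2N_{j,i}+p_{j,i}$.

\begin{lem}
\label{carries}
There is an integer $0\le\nu\le(h-1)\log_2(kN)$ with the following properties. If $N'$ and all $p_a$ lie in the open interval $(N-Q,N+Q)$, then $2^\nu$ divides $c(N',\mathbf p)$. If moreover $N'=N$, the quotient is odd exactly when $\mathbf p=(N,\ldots,N)$.
\end{lem}

\begin{proof}
By Kummer's theorem, the $2$-adic valuation $v\binom{x+y}{y}$ is the number of carries in the binary addition of $x$ and $y$. Fix $j$ and omit it from the notation. Put $H=N-Q$, a multiple of $KQ$. Write $N'=H+B_l$ and $p_i=H+b_i$, with $0<B_l,b_i<2Q$. Then
$$
N_i=(2^{l-i+1}-1)H+B_i,\qquad\text{where } B_{i-1}=2B_i+b_i.
$$
For $1\le i\le l$ we have $B_i\ge1$ and $B_i+b_i<2^{l-i+2}Q\le KQ$. So no carry passes from the low digits to the multiples of $H$, and
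$$
v\binom{N_i+p_i-1}{p_i}=v\binom{2^{l-i+1}H}{H}+v\binom{B_i+b_i-1}{b_i}.
$$
The first summand is at most $\log_2(kN)$ and does not depend on $N'$ or $\mathbf p$. Let $\nu$ be the sum of these first summands over all $(j,i)$. The divisibility follows.

Now let $N'=N$, that is, $B_l=Q$. If all $b_i=Q$, then every $B_i$ is an odd multiple of $Q$, and adding $Q$ to $B_i-1$ produces no carry. Otherwise take the largest $i$ with $b_i\ne Q$. Then $Q$ divides $B_i$ but not $b_i$, and adding $b_i$ to $B_i-1$ produces a carry.
\end{proof}

Let $\tilde R=\Z_2[[x_1,\ldots,x_h]]$ and $\fa=(x_1,\ldots,x_h)\subset\tilde R$. The natural surjection $\tilde R\to R$ maps $\fa^d$ onto $\mathfrak m^d$. So we can lift $e_a$ to $\tilde e_a=y_a+\xi_a$ with $\xi_a\in\fa^{d_a+1}$.

Consider formal sums of homogeneous elements of $\mathbb Q_2[x_1,\ldots,x_h,y_1^{-1},\ldots,y_h^{-1}]$ with degrees bounded below. In this ring the $\tilde e_a$ are invertible, and $\Res$ is defined through the component of degree $-h$. For $\phi\in\mathbb Q_2[[x_1,\ldots,x_h]]$ put
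\begin{equation}
\label{rho}
\rho(\phi)=\Res\frac{\phi}{\prod\tilde e_a^{n_a}}
=\sum_{r_1,\ldots,r_h\ge0}\Res\Bigl(\phi\prod_{a=1}^h\binom{-n_a}{r_a}\frac{\xi_a^{r_a}}{y_a^{n_a+r_a}}\Bigr).
\end{equation}
The sum is finite for degree reasons, and $\rho(\tilde R)\subset\Z_2$. Moreover, $\rho$ vanishes on multiples of $\tilde e_a^{n_a}$, since for them $y_a$ does not occur in the denominators.

\begin{lem}
\label{functional}
Let $\phi\in\tilde R$. Then $\rho(t^M\phi)\in2^\nu\Z_2$. If $\phi\in\fa^{DL-h+1}$, then $\rho(t^M\phi)=0$. If $\phi\in\fa^{DL-h}$ and $\phi_0$ is its component of degree $DL-h$, then
\begin{equation}
\label{top}
2^{-\nu}\rho(t^M\phi)\equiv\Res\frac{\phi_0}{(y_1\cdots y_{h-1}t)^L}\pmod2.
\end{equation}
\end{lem}

\begin{proof}
Let $\phi\in\fa^d$ with $d\ge0$. By (\ref{rho}), $\rho(t^M\phi)$ is a $\Z_2$-combination of the numbers $\Res\bigl(t^M\mu/\prod y_a^{n_a+r_a}\bigr)$, where $\mu$ is a monomial of degree at least $d+\sum(d_a+1)r_a$. Such a number vanishes unless
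\begin{equation}
\label{r-bound}
d+\sum r_a\le DL-h<kL/2.
\end{equation}
This proves the second assertion.

Now substitute (\ref{expansion}) with $N'=N+r_h$, and suppose that the term indexed by $\mathbf p$ has nonzero residue. Each $y_a$ with $a<h$ must remain in the denominator, and the exponent of $t$ must be $-1$. These conditions give
$$
p_a-N<L+r_a,\qquad \sum_{a<h}d_a(p_a-N)=\deg_t\mu+1-L-d_hr_h.
$$
Combining them with (\ref{r-bound}) and $d_b\le k/2$, we obtain $p_a-N<Q$ and
$$
d_a(p_a-N)>-DL-\sum_{b=1}^h d_br_b\ge-kL/2-k^2L/4>-Q.
$$
Also $0\le r_h<Q$. So Lemma~\ref{carries} applies to every contributing term, which proves the first assertion.

If $d=DL-h$, then only $\phi_0$ contributes, and all $r_a=0$. By Lemma~\ref{carries}, only $\mathbf p=(N,\ldots,N)$ survives modulo $2^{\nu+1}$. This term gives (\ref{top}).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
By (\ref{ord2}), the element $2\in R$ has a lift $\theta\in\fa^{2^h-1}$. The ring $\tilde R/(2-\theta)$ is regular of dimension $h$, hence a domain. It surjects onto the $h$-dimensional ring $R$, so $R=\tilde R/(2-\theta)$.

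Lift $F$ to $\tilde F\in\fa^{\ord F}$, and put $d=\ord(2^\nu F)$. By hypothesis $d<L$. We have $\tilde F\theta^\nu\in\fa^d$, and its component of degree $d$ reduces modulo $2$ to the initial form of $2^\nu F$. Let $\prod x_a^{\beta_a}$ be the leading monomial of this nonzero form, in the lexicographic order with $x_h>\dots>x_1$. Since all $\beta_a<L$, we can define a monomial of degree $DL-h-d$ by
$$
\psi=t^{L-1-\beta_h}\prod_{a<h}x_a^{d_aL-1-\beta_a}.
$$
For $\phi=\tilde F\theta^\nu\psi$, the expansion modulo $2$ of the fraction in (\ref{top}) has leading monomial $(x_1\cdots x_h)^{-1}$. So its residue is odd.

By Lemma~\ref{functional}, the number $\rho(t^M\tilde F\theta^i\psi)$ is thus divisible by $2^\nu$ for $i<\nu$, has valuation exactly $\nu$ for $i=\nu$, and is zero for $i>\nu$. Hence
$$
\rho\Bigl(\frac{t^M\tilde F\psi}{2-\theta}\Bigr)=\sum_{i\ge0}2^{-i-1}\rho(t^M\tilde F\theta^i\psi)\notin\Z_2.
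$$
If the lemma failed, we would have $t^M\tilde F=(2-\theta)z+\sum\tilde e_a^{n_a}z_a$ with $z,z_a\in\tilde R$. The left side above would then equal $\rho(z\psi)\in\Z_2$, a contradiction.
\end{proof}

\section{Symmetric nonsingular bilinear maps}
\label{bilinear-sec}

The notation from here on is independent of Sections~\ref{spheres-sec}--\ref{key-sec}. A real bilinear map $B$ is \emph{nonsingular} if $B(x,y)\ne0$ for all nonzero $x$ and $y$. For odd $n$, multiplication of complex polynomials is a symmetric nonsingular map $\R^{n+1}\times\R^{n+1}\to\R^{2n}$. Ghomi and Tabachnikov~\cite[Section~3]{gt} asked whether a smaller target is ever possible. We show that it is.

\begin{thm}
\label{bilinear}
For every $r\ge2$ there is a symmetric nonsingular bilinear map $\R^{4r}\times\R^{4r}\to\R^{8r-4}$.
\end{thm}

The following lemma is a bilinear analogue of the classical method of gluing embeddings of projective spaces by means of normal sections. Compare Rees's embedding of $\R P^7$ in $\R^{11}$~\cite{rees}.

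\begin{lem}
\label{glue}
Let $B_i:V_i\times V_i\to W_i$, for $i=1,2$, be symmetric and nonsingular. Let $C:V_1\times V_2\to W_1\oplus W_2$ be a bilinear map such that
$$
C(a,b)\notin B_1(a,V_1)\oplus B_2(b,V_2)\qquad\text{for all nonzero } a,b.
$$
Then for small $\epsilon>0$ the following symmetric map on $V_1\oplus V_2$ is nonsingular:
$$
B\bigl((a,b),(a',b')\bigr)=\bigl(B_1(a,a'),B_2(b,b')\bigr)+\epsilon\bigl(C(a,b')+C(a',b)\bigr).
$$
\end{lem}

\begin{proof}
Otherwise there is a sequence $\epsilon\to0$ with convergent unit vectors $(a,b)$ and $(a',b')$ on which $B$ vanishes. In the limit $|a||a'|=|b||b'|=0$. After exchanging the two vectors if necessary, we have $a',b\to0$, while $a\to a_0\ne0$ and $b'\to b_0\ne0$. Nonsingularity gives $|B_i(u,v)|\ge c|u||v|$ for some $c>0$, so $a'/\epsilon$ and $b/\epsilon$ are bounded. Divide the equation $B=0$ by $\epsilon$ and pass to a convergent subsequence. We get $C(a_0,b_0)\in B_1(a_0,V_1)\oplus B_2(b_0,V_2)$, a contradiction.
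\end{proof}

Let $\HH$ be the quaternions, with units $\qi,\qj,\qk$. Our building block is the symmetric map
$$
B_0(a,a')=\bigl(\im(\bar a\qi a'),\im(\bar a\qj a')\bigr)\in(\im\HH)^2.
$$
For $a\ne0$, its first component vanishes only if $a'=\lambda\qi a$ with $\lambda\in\R$, and
\begin{equation}
\label{block}
B_0(a,\lambda\qi a)=(0,-\lambda\bar a\qk a).
\end{equation}
In particular, $B_0$ is nonsingular.

\begin{proof}[Proof of Theorem~\ref{bilinear}]
By induction on $r$ we construct a symmetric bilinear map $B:\HH^r\times\HH^r\to\R^{8r-4}$ and bilinear maps $T_1,\ldots,T_{r-1}:\HH^r\times\HH\to\R^{8r-4}$ with the following property.

\smallskip
$(*)$ \emph{If $x\ne0$ and the first $s\ge0$ coordinates of $x$ vanish, then the linear map
$$
(y,a_1,\ldots,a_s)\mapsto B(x,y)+T_1(x,a_1)+\dots+T_s(x,a_s)
$$
is injective.}
\smallskip

The case $s=0$ says that $B$ is nonsingular.

\emph{The case $r=2$.} Take $B_1=B_2=B_0$ and
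$$
C(a,b)=\bigl(0,\ \im(\bar ab),\ 0,\ \im(\bar b\qi a)\bigr)\in(\im\HH)^4=\R^{12}.
$$
Suppose that $a,b\ne0$ and $C(a,b)\in B_0(a,\HH)\oplus B_0(b,\HH)$. By (\ref{block}) we have $b\in(\R+\R\qk)a$ and $\qi a\in(\R+\R\qk)b$. Then $\qi\in\R+\R\qk$, which is false. So Lemma~\ref{glue} gives a nonsingular $B$.

Put $T_1(x,a)=\bigl(\im(\bar x_2a),0,0,\im(\bar x_2\qj a)\bigr)$. For $x=(0,x_2)\ne0$, the sum $B(x,y)+T_1(x,a)$ equals
$$
\Bigl(\im(\bar x_2a),\ \epsilon\im(\bar y_1x_2),\ \im(\bar x_2\qi y_2),\ \im\bigl(\bar x_2(\qj y_2+\epsilon\qi y_1+\qj a)\bigr)\Bigr).
$$
If the first three components vanish, then $a=\alpha x_2$, $y_1=\beta x_2$ and $y_2=\gamma\qi x_2$, with $\alpha,\beta,\gamma$ real. The last component is then $\bar x_2(-\gamma\qk+\epsilon\beta\qi+\alpha\qj)x_2$. It vanishes only for $\alpha=\beta=\gamma=0$, which proves $(*)$.

\emph{The step from $r$ to $r+1$.} Write the points of $\HH^{r+1}$ as $(x_0,x)$ with $x=(x_1,\ldots,x_r)$. Take $B_1=B_0$, now regarded as a map to $\HH^2$, take $B_2=B$, and put
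$$
C(a,x)=\bigl(\re(\bar a\qk x_1),\ \bar ax_1,\ T_1(x,a)\bigr)\in\HH\oplus\HH\oplus\R^{8r-4}.
$$
Suppose that $a,x\ne0$ and $C(a,x)=(B_0(a,a'),B(x,y))$. The first component is both real and imaginary, so it is zero. By (\ref{block}) the second component gives $x_1=-\lambda\qk a$. Then $0=\re(\bar a\qk x_1)=\lambda|a|^2$, so $x_1=0$. Now the equality $T_1(x,a)=B(x,y)$ contradicts $(*)$. Thus Lemma~\ref{glue} gives a nonsingular $B'$ on $\HH^{r+1}$, with values in $\R^{8r+4}$.

With the conventions $x_{r+1}=0$ and $T_r=T_{r+1}=0$, define for $0\le j\le r$
$$
T'_j\bigl((x_0,x),a\bigr)=\bigl(\bar ax_j+\re(\bar a\qk x_{j+1}),\ \bar ax_{j+1},\ T_{j+1}(x,a)\bigr).
$$
We verify $(*)$ for $B',T'_1,\ldots,T'_r$. It suffices to consider $x_0=\dots=x_{s-1}=0\ne x_s$, where $1\le s\le r$. With $a_0=\epsilon y_0$ we have
$$
B'\bigl((0,x),(y_0,y)\bigr)=(0,0,B(x,y))+T'_0\bigl((0,x),a_0\bigr).
$$
So an element of the kernel in $(*)$ satisfies
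\begin{gather*}
\bar a_sx_s+\re(\bar a_{s-1}\qk x_s+\bar a_s\qk x_{s+1})=0,\qquad
\bar a_{s-1}x_s+\bar a_sx_{s+1}=0,\\
B(x,y)+\sum_{j=0}^sT_{j+1}(x,a_j)=0.
\end{gather*}
By the first equation $\bar a_sx_s$ is real, so $a_s=\lambda x_s$ with $\lambda\in\R$. The second gives $\bar a_{s-1}=-\lambda\bar x_sx_{s+1}x_s^{-1}$. The real part of a product is invariant under cyclic permutations, so
$$
\re(\bar a_{s-1}\qk x_s)=-\lambda\re(x_{s+1}\bar x_s\qk)=-\re(\bar a_s\qk x_{s+1}).
$$
The first equation now reads $\lambda|x_s|^2=0$. Hence $a_s=a_{s-1}=0$. The third equation then involves only $B$ and $T_1,\ldots,T_{s-1}$, and the first $s-1$ coordinates of $x$ vanish. By the inductive hypothesis, $y$ and all the remaining $a_j$ are zero.
\end{proof}

\section{Some $4$-regular embeddings of spheres}
\label{upper-sec}

We now restrict the graph of the quadratic map $B(x,x)$ to the sphere, as was done for totally skew embeddings in~\cite{gt}.

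\begin{thm}
\label{upper}
Let $n\ge7$ and $n\equiv3\pmod4$. Then there is a linearly $4$-regular map $S^n\to\R^{3n}$. In particular $m(n,4)\le3n$, and (\ref{chisholm}) fails for these $n$.
\end{thm}

\begin{proof}
Theorem~\ref{bilinear} gives a symmetric nonsingular map $B:\R^{n+1}\times\R^{n+1}\to\R^{2n-2}$. For $x\in S^n$ put
$$
f(x)=(1,x,B(x,x))\in\R\oplus\R^{n+1}\oplus\R^{2n-2}=\R^{3n}.
$$
Suppose that $\sum_{i=1}^4c_if(x_i)=0$, where the points $x_i$ are distinct and, say, $c_4\ne0$. Then $\sum c_i=0$ and $\sum c_ix_i=0$. So the four points are coplanar and lie on a circle. Let $o$ be its center. The symmetric tensor
$$
\tau=\sum c_i\,x_i\otimes x_i=\sum c_i\,(x_i-o)\otimes(x_i-o)
$$
has rank at most $2$ and trace zero.

If $\tau$ were zero, we would have $\sum c_iq(x_i)=0$ for every polynomial $q$ of degree at most $2$. This fails for the product of the equations of the lines $x_1x_2$ and $x_1x_3$ in the plane of the circle. So $\tau=u\otimes u-v\otimes v$ with $u,v$ nonzero and orthogonal. Then
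$$
0=\sum c_iB(x_i,x_i)=B(u,u)-B(v,v)=B(u+v,u-v),
$$
which contradicts nonsingularity.
\end{proof}

\begin{rem}
We do not know whether the error term in (\ref{main}) must grow with $n$. For $k\ge5$ that is not a power of two, the gap between the leading coefficients $k-\alpha_2(k)$ and $k-1$ also remains open.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ast} L.~Astey, Geometric dimension of bundles over real projective spaces, \emph{Quart. J. Math.} 31 (1980), 139--155.

\bibitem{bcclz} P.~Blagojevi\'c, F.~Cohen, M.~Crabb, W.~L\"uck, G.~Ziegler, \emph{Equivariant Cohomology of Configuration Spaces Mod 2: The State of the Art}, Lecture Notes in Math. 2282, Springer, 2021; arXiv:2004.12350.

\bibitem{blz} P.~Blagojevi\'c, W.~L\"uck, G.~Ziegler, On highly regular embeddings, \emph{Trans. Amer. Math. Soc.} 368 (2016), 2891--2912.

\bibitem{brs} V.~Boltyanskii, S.~Ryshkov, Yu.~Shashkin, On $k$-regular imbeddings and on applications to theory of function approximation, \emph{Uspekhi Mat. Nauk} 15:6 (1960), 125--132.

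\bibitem{bor} K.~Borsuk, On the $k$-independent subsets of the Euclidean space and of the Hilbert space, \emph{Bull. Acad. Polon. Sci. Cl. III} 5 (1957), 351--356.

\bibitem{bjjm} J.~Buczy\'nski, T.~Januszkiewicz, J.~Jelisiejew, M.~Micha\l ek, Constructions of $k$-regular maps using finite local schemes, \emph{J. Eur. Math. Soc.} 21 (2019), 1775--1808.

\bibitem{chi} M.~Chisholm, $k$-regular mappings of $2^n$-dimensional Euclidean space, \emph{Proc. Amer. Math. Soc.} 74 (1979), 187--190.

\bibitem{ch} F.~Cohen, D.~Handel, $k$-regular embeddings of the plane, \emph{Proc. Amer. Math. Soc.} 72 (1978), 201--204.

\bibitem{dav} D.~Davis, A strong non-immersion theorem for real projective spaces, \emph{Ann. of Math.} 120 (1984), 517--528.

\bibitem{dri} V.~Drinfeld, Elliptic modules, \emph{Math. USSR Sbornik} 23 (1974), 561--592.

\bibitem{fh} F.~Frick, M.~Harrison, On inscribed trapezoids and affinely $3$-regular maps, arXiv:2109.05985.

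\bibitem{gt} M.~Ghomi, S.~Tabachnikov, Totally skew embeddings of manifolds, \emph{Math. Z.} 258 (2008), 499--512.

\bibitem{hkr} M.~Hopkins, N.~Kuhn, D.~Ravenel, Generalized group characters and complex oriented cohomology theories, \emph{J. Amer. Math. Soc.} 13 (2000), 553--594.

\bibitem{hung} Nguyen H.~V.~Hung, The mod $2$ equivariant cohomology algebras of configuration spaces, \emph{Pacific J. Math.} 143 (1990), 251--286.

\bibitem{kar} R.~Karasev, Regular embeddings of manifolds and topology of configuration spaces, arXiv:1006.0613.

\bibitem{rees} E.~Rees, Embeddings of real projective spaces, \emph{Topology} 10 (1971), 309--312.

\bibitem{str} N.~Strickland, Finite subgroups of formal groups, \emph{J. Pure Appl. Algebra} 121 (1997), 161--208.

\end{thebibliography}

\end{document}
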